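\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sharp bounds for higher Steklov eigenvalues]{Sharp bounds for all Steklov eigenvalues of the annulus and the M\"obius band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $k$, the supremum of the $k$-th Steklov eigenvalue times the boundary length over all smooth metrics on the annulus and on the M\"obius band. It is $4\pi/T_0+2\pi(k-1)$ for the annulus, where $T_0=\coth T_0$, and $2\pi\sqrt3+2\pi(k-1)$ for the M\"obius band. For $k\geq2$ no smooth metric attains it. This answers two questions of Fraser and Schoen, and shows that their construction, which attaches $k-1$ disks to the critical catenoid or the critical M\"obius band, is optimal. The proof counts small eigenvalues by means of vector valued test functions and a Fredholm index. We also extend the Hersch--Payne--Schiffer inequality to all non-orientable surfaces, with the optimal coefficient of $k$.
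\end{abstract}

\maketitle

\section{Introduction}

In this paper we solve the maximization problem for the higher Steklov eigenvalues of the annulus and the M\"obius band. Let $(M,g)$ be a compact connected surface with non-empty boundary and outward unit normal $\nu$. A number $\sigma$ is a Steklov eigenvalue if some non-zero harmonic function satisfies $\p_\nu u=\sigma u$ along $\p M$. We list the eigenvalues with multiplicity as $0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$, and set
\[
 \bar\sigma_k(g)=\sigma_k(g)L_g(\p M),\qquad \sigma_k^*(M)=\sup_g\bar\sigma_k(g),
\]
where $L_g$ denotes length and $g$ ranges over all smooth metrics.

For the disk the problem is completely understood. The inequality $\bar\sigma_k\leq2\pi k$ is due to R. Weinstock \cite{W} for $k=1$ and to J. Hersch, L. Payne, and M. Schiffer \cite{HPS} in general. A. Girouard and I. Polterovich \cite{GP} proved that it is sharp for every $k$ and strict for $k=2$. A. Fraser and R. Schoen \cite{FS3} proved that it is strict for all $k\geq2$; see \cite{V} for domains with rough boundary.

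For the annulus and the M\"obius band, Fraser and Schoen \cite{FS2} showed that $\bar\sigma_1$ is maximized by two free boundary minimal surfaces, the critical catenoid and the critical M\"obius band. The maximal values are $4\pi/T_0$ and $2\pi\sqrt3$, where $T_0\approx1.1997$ is the positive root of $t=\coth t$. The maximizers are unique up to $\sigma$-homothety, that is, up to conformal diffeomorphisms whose conformal factor is constant on the boundary. In \cite{FS3} they proved a gluing theorem and used it to attach $k-1$ disks to these surfaces. This gives
\begin{equation}\label{eq:lower}
 \sigma_k^*(M)\geq\sigma_1^*(M)+2\pi(k-1),
\end{equation}
which for $k\geq 2$ exceeds the suprema over $S^1$-invariant metrics found in \cite{FTY} and \cite{FSa}. They asked whether equality holds in (\ref{eq:lower}) for these two surfaces, and suggested that there might be no maximizing metric when $k\geq2$ \cite[Remark 5.4]{FS3}. The best upper bounds for $k\geq 2$ that we know of are $2\pi(k+1)$ for the annulus, due to M. Karpukhin \cite{K1}, and $8\pi k$ for the M\"obius band, due to V. Medvedev \cite{M}. We answer both questions affirmatively.

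\begin{theorem}\label{thm:annulus}
For every smooth metric $g$ on the annulus and every $k\geq1$,
\[
 \bar\sigma_k(g)\leq\frac{4\pi}{T_0}+2\pi(k-1),
\]
and the right hand side is the supremum of $\bar\sigma_k$. Equality holds if and only if $k=1$ and $g$ is $\sigma$-homothetic to the critical catenoid.
\end{theorem}

\begin{theorem}\label{thm:mobius}
For every smooth metric $g$ on the M\"obius band and every $k\geq1$,
\[
 \bar\sigma_k(g)\leq2\pi\sqrt3+2\pi(k-1),
\]
and the right hand side is the supremum of $\bar\sigma_k$. Equality holds if and only if $k=1$ and $g$ is $\sigma$-homothetic to the critical M\"obius band.
\end{theorem}

The new assertions are the upper bounds and their strictness for $k\geq2$. Our argument also covers $k=1$, where it recovers the inequalities of \cite{FS2} without using the existence of a maximizing metric. The corresponding results for the Laplacian on the sphere and the projective plane were proved in \cite{KNPP} and \cite{K2} using harmonic maps. For the second eigenvalue of the torus see the recent preprint \cite{Pi}.

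In Section \ref{sec:count} we prove the estimate on which both theorems rest. We compare the Dirichlet-to-Neumann map, acting on $\CC^n$-valued functions, with a first order system on the boundary. For such a system the boundary density can be made constant by a change of gauge, and a Fredholm index shows that no test functions are lost in the process. What remains is a problem about small matrices, in which the metric enters only through its conformal class and the lengths of its boundary curves. We solve this problem for the annulus in Section \ref{sec:annulus} and for the M\"obius band in Section \ref{sec:mobius}.

With $n=1$ and holomorphic test functions, the method is a reformulation of the conjugate harmonic function argument of \cite{HPS}, and on the annulus it gives the bound of \cite{K1}. The Fredholm theory involved is the classical theory of Toeplitz operators \cite[Chapter 7]{D}, and the scalar operator which appears is familiar as the Lax operator of the Benjamin--Ono equation \cite{GK}. Bounding the number of small eigenvalues through the index of a form on vector valued functions is an idea used in \cite{K2}. The sharp constants come from the particular systems with $n=2$ and $n=3$ constructed below.

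Finally, in Section \ref{sec:nonorientable} we consider general non-orientable surfaces. For an orientable surface of genus $\gamma$ with $m$ boundary components, the bound of \cite{K1} is $\bar\sigma_k\leq2\pi(k+\gamma+m-1)$. In the non-orientable case Medvedev \cite{M} proved that $\bar\sigma_k\leq4\pi k(\gamma+2m)$, where $\gamma$ is the genus of the orientable double cover, and asked for a bound which is linear in $k+\gamma+m$. Our $\CC^2$-valued test functions provide one.

\begin{theorem}\label{thm:nonorientable}
Let $M$ be a compact connected non-orientable surface with $m\geq1$ boundary components, whose orientable double cover has genus $\gamma$. For every smooth metric $g$ on $M$ and every $k\geq1$,
\[
 \bar\sigma_k(g)\leq2\pi(k+\gamma+m).
\]
\end{theorem}

The coefficient of $k$ cannot be lowered, since attaching disks shows that $\sigma_k^*(M)\geq2\pi k$ for every surface.

\section{Counting small Steklov eigenvalues}\label{sec:count}

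In this section we bound the number of Steklov eigenvalues below $1$ in terms of the lengths of the boundary components.

\subsection{Preliminaries}\label{sec:prelim}
Throughout the paper we fix $k\geq1$ and scale the metric so that $\sigma_k(g)=1$. Then $\bar\sigma_k(g)=L_g(\p M)$. Let $N$ be the number of eigenvalues less than $1$, including $\sigma_0$, so that
\[
 N\leq k.
\]
For $f:M\to\CC^n$ let
\[
 Q(f)=\int_M|\nabla f|^2\,dv-\int_{\p M}|f|^2\,ds.
\]

\begin{lemma}\label{lem:minmax}
Let $Z$ be a complex vector space of harmonic functions $M\to\CC^n$ of finite energy on which $Q\leq0$. If $\dim Z>nN$, then $Z$ contains a non-zero $f$ with $\p_\nu f=f$ on $\p M$, and hence with $Q(f)=0$. In particular, if $Q$ is negative definite on $Z$, then $\dim Z\leq nN$.
\end{lemma}

\begin{proof}
Choose a non-zero $f\in Z$ whose components are orthogonal in $L^2(\p M)$ to the first $N$ eigenfunctions. If $c_l\in\CC^n$ are its coefficients in an orthonormal basis of eigenfunctions, then $0\geq Q(f)=\sum_{l\geq N}(\sigma_l-1)|c_l|^2$. Thus $c_l=0$ unless $\sigma_l=1$.
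\end{proof}

Let $S^1=\mathbb R/2\pi\ZZ$. A Riemannian annulus is conformally diffeomorphic, for some $T>0$, to $A_T=[-T,T]\times S^1$ with the metric $dt^2+d\theta^2$. Its boundary components are $\Gamma_1=\{t=T\}$ and $\Gamma_2=\{t=-T\}$. A Riemannian M\"obius band is conformally diffeomorphic to the quotient $M_T$ of some $A_T$ by $(t,\theta)\mapsto(-t,\theta+\pi)$, and we identify its boundary with $\Gamma_1$. We write $m\in\{1,2\}$ for the number of boundary components. The Dirichlet integral is conformally invariant, so we compute it in the flat metric. On $\Gamma_h$ we write the arclength of $g$ as $ds=\rho_h\,d\theta$, and put
\[
 \ell_h=\frac1{2\pi}\int_0^{2\pi}\rho_h\,d\theta,\qquad\text{so that}\qquad \bar\sigma_k(g)=2\pi\sum_{h=1}^m\ell_h.
\]

The metric is $\sigma$-homothetic to the critical catenoid exactly when $M=A_{T_0}$ and $\rho_1=\rho_2$ is constant. It is $\sigma$-homothetic to the critical M\"obius band exactly when $M=M_{T_*}$, where $\coth T_*=\sqrt3$, and $\rho_1$ is constant. See \cite[Section 3]{FS1} and \cite[Section 7]{FS2}.

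We record the result of separating variables. On $A_T$, the harmonic function $f$ with boundary values $x_he^{ij\theta}$ on $\Gamma_h$ satisfies
\begin{equation}\label{eq:energy-annulus}
 \frac1{2\pi}\int_{A_T}|\nabla f|^2
 =j|x_1|^2-j|x_2|^2+\frac{|e^{-jT}x_1-e^{jT}x_2|^2}{s_j},
\end{equation}
where $s_j=\sinh(2jT)/j$ for $j\neq0$ and $s_0=2T$. For $j\neq0$ this Hermitian form has eigenvalues $j\tanh jT$ and $j\coth jT$. On $M_T$, the harmonic function with boundary values $e^{ij\theta}$ satisfies
\begin{equation}\label{eq:energy-mobius}
 \frac1{2\pi}\int_{M_T}|\nabla f|^2=\Lambda_j:=
 \begin{cases} j\tanh jT& j\text{ even},\\ j\coth jT& j\text{ odd}.\end{cases}
\end{equation}

\subsection{Comparison with a first order system}
Let $M$ be $A_T$ or $M_T$. A \emph{comparison system} of rank $n$ consists of
\begin{itemize}
\item a diagonal $n\times n$ matrix $S$ with integer entries;
\item for each $h=1,\ldots,m$, two commuting Hermitian $n\times n$ matrices $J_h$ and $B_h$ with $J_h^2=I$.
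\end{itemize}
Given $j\in\ZZ$ and $x=(x_1,\ldots,x_m)\in(\CC^n)^m$, let $f_{j,x}:M\to\CC^n$ be the harmonic function equal to $e^{ij\theta}e^{i\theta S}x_h$ on $\Gamma_h$. Define Hermitian forms on $(\CC^n)^m$ by
\[
 E_j(x)=\frac1{2\pi}\int_M|\nabla f_{j,x}|^2,\qquad
 P_j(x)=\sum_{h=1}^m\langle(jJ_h+B_h)x_h,x_h\rangle.
\]
We associate to the system the integers
\begin{align*}
 \kappa_j&=\text{the largest dimension of a subspace on which }E_j\leq P_j,\\
 \mu_j&=\sum_{h=1}^m\#\{\text{eigenvalues of }jJ_h+B_h\text{ which are }\geq\ell_h\},\\
 \mu_j'&=\sum_{h=1}^m\#\{\text{eigenvalues of }jJ_h+B_h\text{ which are }>\ell_h\}.
\end{align*}
If each $\rho_h$ is constant, a dimension count gives at least $\kappa_j-\mu_j$ negative directions for $Q$ among the functions $f_{j,x}$. The next proposition says that the sum of these numbers is a lower bound for the index of $Q$ for arbitrary densities.

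\begin{proposition}\label{prop:count}
Suppose that $\kappa_j\geq\mu_j$ for all large $|j|$. Then $\kappa_j=\mu_j=\mu_j'$ for all large $|j|$, and the following hold.
\begin{enumerate}
\item[(i)] $nN\geq\sum_{j\in\ZZ}(\kappa_j-\mu_j)$.
\item[(ii)] If $nN<\sum_{j\in\ZZ}(\kappa_j-\mu_j')$, then there is a non-zero smooth function $F=(F_1,\ldots,F_m):S^1\to(\CC^n)^m$ such that
\begin{equation}\label{eq:ode}
 -iJ_hF_h'+B_hF_h=\rho_hF_h\qquad\text{for each }h,
\end{equation}
and each Fourier coefficient $\widehat F(j)$ lies in the kernel of the Hermitian matrix of $E_j-P_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Diagonalize each pair $J_h,B_h$ in an orthonormal basis. This gives coordinates $x^\alpha$, $1\leq\alpha\leq nm$, on $(\CC^n)^m$ in which
\[
 P_j(x)=\sum_\alpha(\varepsilon_\alpha j+\lambda_\alpha)|x^\alpha|^2,\qquad\varepsilon_\alpha=\pm1,\quad\lambda_\alpha\in\mathbb R.
\]
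Each $\alpha$ belongs to one boundary component $\Gamma_h$, and we write $\rho_\alpha=\rho_h$ and $\ell_\alpha=\ell_h$. Let $\Pi_j$ be the projection onto the coordinates with $\varepsilon_\alpha j+\lambda_\alpha\geq\ell_\alpha$. Its range $Y_j$ has dimension $\mu_j$. For large $|j|$ these are the coordinates with $\varepsilon_\alpha j>0$, and $\mu_j=\mu_j'$.

Choose a subspace $V_j$ of dimension $\kappa_j$ on which $E_j\leq P_j$. By (\ref{eq:energy-annulus}) and (\ref{eq:energy-mobius}) we have $E_j(x)\geq(|j|-C)|x|^2$, with $C$ independent of $j$. Hence for large $|j|$ and $x\in V_j$,
\begin{equation}\label{eq:close}
 0\geq E_j(x)-P_j(x)\geq2|j|\,|x-\Pi_jx|^2-C'|x|^2.
\end{equation}
Thus $\Pi_j:V_j\to Y_j$ is injective for large $|j|$. Since $\kappa_j\geq\mu_j$ it is an isomorphism, and by (\ref{eq:close}) its inverse is bounded uniformly in $j$.

Let $H$ be the space of $W^{1,2}$ functions $F:S^1\to(\CC^n)^m$, with $\|F\|^2=\sum_j(1+j^2)|\widehat F(j)|^2$. Consider the closed subspaces
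\[
 V=\{F:\widehat F(j)\in V_j\text{ for all }j\},\qquad Y=\{F:\widehat F(j)\in Y_j\text{ for all }j\},
\]
and the orthogonal projection $\Pi:H\to Y$. By the previous paragraph, $\Pi|_V:V\to Y$ is Fredholm of index $\sum_j(\kappa_j-\mu_j)$. By (\ref{eq:close}), $(I-\Pi)|_V$ is compact.

Since $\rho_\alpha$ has mean $\ell_\alpha$, there is a smooth real function $\psi_\alpha$ on $S^1$ with $\psi_\alpha'=\rho_\alpha-\ell_\alpha$. For $0\leq s\leq1$ let $U_s:H\to H$ multiply $F^\alpha$ by $e^{is\varepsilon_\alpha\psi_\alpha}$. In each coordinate, $\Pi$ agrees up to finite rank with the projection onto the positive or onto the negative frequencies. The commutator of such a projection with a smooth function has a smooth kernel, so $[\Pi,U_s^{\pm1}]$ is compact on $H$. It follows that $\Pi U_s^{-1}|_Y$ is Fredholm, with parametrix $\Pi U_s|_Y$. Therefore
\[
 \Pi U_s^{-1}|_V=(\Pi U_s^{-1}|_Y)(\Pi|_V)+\Pi U_s^{-1}(I-\Pi)|_V
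\]
is a norm continuous family of Fredholm operators from $V$ to $Y$. Its index does not depend on $s$, and so the kernel $K$ of $\Pi U_1^{-1}|_V$ satisfies
\[
 \dim K\geq\sum_j(\kappa_j-\mu_j).
\]

Let $F\in K$, let $G=U_1^{-1}F$, and let $f$ be the harmonic function equal to $e^{i\theta S}F_h$ on $\Gamma_h$. Since $F\in V$,
\[
 \frac1{2\pi}\int_M|\nabla f|^2=\sum_jE_j(\widehat F(j))\leq\sum_jP_j(\widehat F(j)).
\]
Consequently
\begin{align}
 Q(f)&\leq\sum_\alpha\int_0^{2\pi}\overline{F^\alpha}\,(-i\varepsilon_\alpha\p_\theta+\lambda_\alpha-\rho_\alpha)F^\alpha\,d\theta\notag\\
 &=\sum_\alpha\int_0^{2\pi}\overline{G^\alpha}\,(-i\varepsilon_\alpha\p_\theta+\lambda_\alpha-\ell_\alpha)G^\alpha\,d\theta\notag\\
 &=2\pi\sum_{\alpha,j}(\varepsilon_\alpha j+\lambda_\alpha-\ell_\alpha)|\widehat{G^\alpha}(j)|^2.\label{eq:negative}
\end{align}
Because $\Pi G=0$, only terms with negative coefficient occur in (\ref{eq:negative}). Thus $Q(f)<0$ when $F\neq0$, and (i) follows from Lemma \ref{lem:minmax}.

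For (ii), repeat the construction with $\Pi_j$ defined by the strict inequality $\varepsilon_\alpha j+\lambda_\alpha>\ell_\alpha$. Now $\dim K>nN$, and all terms of (\ref{eq:negative}) are non-positive. By Lemma \ref{lem:minmax} there is a non-zero $F\in K$ for which $f$ satisfies the Steklov condition with eigenvalue $1$. In particular $F$ is smooth and $Q(f)=0$. Then every term of (\ref{eq:negative}) vanishes, so $(-i\varepsilon_\alpha\p_\theta+\lambda_\alpha-\ell_\alpha)G^\alpha=0$, which is (\ref{eq:ode}). The normal derivative of $f$ on $\Gamma_h$ in the flat metric is therefore
\[
 \rho_hf=e^{i\theta S}(-iJ_hF_h'+B_hF_h).
\]
Taking Fourier coefficients shows that the matrices of $E_j$ and $P_j$ agree on $\widehat F(j)$.
\end{proof}

\section{The annulus}\label{sec:annulus}

In this section we prove Theorem \ref{thm:annulus}. Let $M=A_T$, and write
\[
 \ell_1=p_1+a,\qquad\ell_2=p_2+b,
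\]
where $p_1,p_2\geq0$ are integers and $a,b\in(0,1]$. We will repeatedly use the following observation. If $j\in\ZZ$, $0\leq a'<a$ and $0\leq b'<b$, then
\begin{equation}\label{eq:round}
 j+a'\geq\ell_1\iff j>p_1,\qquad j+b'\geq\ell_2\iff j>p_2.
\end{equation}
Let $\mu_j^0=0$ for $-p_2\leq j\leq p_1$, and $\mu_j^0=1$ otherwise. Thus
\[
 \sum_j(1-\mu_j^0)=p_1+p_2+1.
\]

\subsection{Three comparison systems}
We give three conditions on $(a,b,T)$, each of which implies $N\geq p_1+p_2+2$. None of them involves $p_1$ or $p_2$, and this is why all $k$ can be treated at once. The first applies to long annuli. It comes from test functions which are linear in $t$, as used for $\sigma_1$ in \cite{FS1}.

\begin{lemma}\label{lem:long}
We always have $N\geq p_1+p_2+1$. If $2T>1/a+1/b$, then $N\geq p_1+p_2+2$.
\end{lemma}

\begin{proof}
Take $n=1$, $S=0$, $J_1=1$, $J_2=-1$, $B_1=a'$ and $B_2=b'$, with $0\leq a'<a$ and $0\leq b'<b$. By (\ref{eq:round}) we have $\mu_j=\mu_j^0$. By (\ref{eq:energy-annulus}),
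\begin{equation}\label{eq:scalar}
 E_j(x)-P_j(x)=\frac{|e^{-jT}x_1-e^{jT}x_2|^2}{s_j}-a'|x_1|^2-b'|x_2|^2.
\end{equation}
Hence $\kappa_j\geq1$ for all $j$, and Proposition \ref{prop:count} gives the first claim. If $2T>1/a+1/b$, we can choose $a',b'>0$ with $1/a'+1/b'\leq2T$. The Schwarz inequality then gives $|x_1-x_2|^2\leq2T(a'|x_1|^2+b'|x_2|^2)$. Thus $\kappa_0=2$, and the second claim follows.
\end{proof}

The second condition applies to short annuli. Here we use a holomorphic and an antiholomorphic function whose values in $\CC^2$ are orthogonal at every point.

\begin{lemma}\label{lem:short}
If $e^{4T}(1-a)(1-b)<ab$, then $N\geq p_1+p_2+2$.
\end{lemma}

\begin{proof}
By continuity along the segment from $(a,b)$ to $(0,0)$, there are $a'\in(0,a)$ and $b'\in(0,b)$ with $e^{4T}(1-a')(1-b')=a'b'$. We can therefore choose $t_0\in\mathbb R$ so that the holomorphic function $w=e^{t-t_0+i\theta}$ satisfies
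\[
 |w|^2=\frac{a'}{1-a'}\ \text{ on }\Gamma_1,\qquad|w|^2=\frac{1-b'}{b'}\ \text{ on }\Gamma_2.
\]
Take $n=2$ and $S=\diag(0,1)$, and consider the orthonormal bases
\begin{align*}
 v_1&=(\sqrt{1-a'},\sqrt{a'}),& v_1^\perp&=(-\sqrt{a'},\sqrt{1-a'}),\\
 v_2&=(\sqrt{b'},\sqrt{1-b'}),& v_2^\perp&=(-\sqrt{1-b'},\sqrt{b'}).
\end{align*}
Let $J_h$ and $B_h$ be the matrices, diagonal in the basis $v_h,v_h^\perp$, for which $jJ_h+B_h$ has the eigenvalues
\begin{equation}\label{eq:four}
\begin{aligned}
 j+a'&\ \text{ on }v_1,&\qquad -j-1+a'&\ \text{ on }v_1^\perp,\\
 -j-1+b'&\ \text{ on }v_2,& j+b'&\ \text{ on }v_2^\perp.
\end{aligned}
\end{equation}
By (\ref{eq:round}), the contribution of $\Gamma_h$ to $\mu_j$ is $0$ if $-p_h-1\leq j\leq p_h$, and $1$ otherwise. Hence $\sum_j(2-\mu_j)=2(p_1+p_2+2)$. By Proposition \ref{prop:count} it suffices to show that $\kappa_j\geq2$ for every $j$.

Let
\[
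 \Phi=(w^j,w^{j+1}),\qquad\Psi=(-\bar w^{-j},\bar w^{-j-1}).
\]
Then $\Phi=f_{j,x}$ and $\Psi=f_{j,y}$, where $x_h$ is a non-zero multiple of $v_h$ and $y_h$ is a non-zero multiple of $v_h^\perp$. We have $\p_t\Phi=(j+S)\Phi$ and $\p_t\Psi=-(j+S)\Psi$. Green's formula and (\ref{eq:four}) give
\begin{align*}
 E_j(x)&=(j+a')|x_1|^2-(j+1-b')|x_2|^2=P_j(x),\\
 E_j(y)&=-(j+1-a')|y_1|^2+(j+b')|y_2|^2=P_j(y).
\end{align*}
The vectors $x$ and $y$ are orthogonal for $P_j$ by construction. They are also orthogonal for $E_j$, since $d\Phi$ has type $(1,0)$ and $d\Psi$ has type $(0,1)$. Thus $E_j=P_j$ on their span.
\end{proof}

The third condition covers the intermediate range. It uses the frequencies $-1,0,1$ of the coordinate functions of the catenoid. Put
\begin{equation}\label{eq:r}
 r=e^{4T}\,\frac{(1-a)(1-b)}{(1+a)(1+b)}.
\end{equation}
If $a,b<1$, then $r=e^{-2d}$ with $d=\artanh a+\artanh b-2T$.

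\begin{lemma}\label{lem:middle}
Suppose that $a,b\in[\frac23,1)$, that $\frac15\leq r<1$, and that
\begin{equation}\label{eq:artanh}
 \artanh a+\artanh b\geq\frac1a+\frac1b.
\end{equation}
Then $N\geq p_1+p_2+2$.
\end{lemma}

\begin{proof}
Take $n=3$, label the coordinates of $\CC^3$ by $q\in\{-1,0,1\}$, and let $S=\diag(-1,0,1)$. Define
\[
 c_{-1}=e^{2T}\frac{1-b}{1+b},\qquad c_0=2\sqrt r,\qquad c_1=e^{2T}\frac{1-a}{1+a},
\]
so that $c_{-1}c_1=r$. Let $u,v\in\mathbb R^3$ have coordinates $u_q=\sqrt{c_q}\,e^{-qT}$ and $v_q=\sqrt{c_q}\,e^{qT}$. We use the system
\[
 J_1=I,\quad B_1=S+\frac{uu^*}{\eta_1},\qquad J_2=-I,\quad B_2=-S+\frac{vv^*}{\eta_2},
\]
where $\eta_1,\eta_2>0$ are to be chosen.

\smallskip
\emph{Step 1: the choice of $\eta_1$ and $\eta_2$.} Let
\[
 \phi_a(\lambda)=\frac{1-a}{(1+a)(\lambda-1)}+\frac{2\sqrt r}{\lambda}+\frac{r(1+a)}{(1-a)(\lambda+1)},
\]
and define $\phi_b$ in the same way, with the same $r$. Then
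\[
 \sum_q\frac{u_q^2}{\lambda-q}=\phi_a(\lambda),\qquad\sum_q\frac{v_q^2}{\lambda+q}=\phi_b(\lambda).
\]
Put $R=\sum_qc_qs_q=4T\sqrt r+(c_{-1}+c_1)\sinh2T$. We compute
\begin{align*}
 \phi_a(a)&=-\frac1{1+a}+\frac{2\sqrt r}a+\frac r{1-a},\\
 R&=4T\sqrt r+\frac r2\Big(\frac{1+a}{1-a}+\frac{1+b}{1-b}\Big)-\frac12\Big(\frac{1-a}{1+a}+\frac{1-b}{1+b}\Big),
\end{align*}
and therefore
\begin{align*}
 R-\phi_a(a)-\phi_b(b)&=1-r+2\sqrt r\Big(2T-\frac1a-\frac1b\Big)\\
 &=2\sqrt r\Big(\sinh d+2T-\frac1a-\frac1b\Big).
\end{align*}
Since $r<1$ we have $\sinh d>d$, so this is positive by (\ref{eq:artanh}). We fix $\eta_1>\phi_a(a)$ and $\eta_2>\phi_b(b)$ with $\eta_1+\eta_2=R$. Step 2 will show that both are positive.

\smallskip
\emph{Step 2: the numbers $\mu_j$.} Direct calculation gives
\begin{align*}
 a(1-a)\big(\phi_a(a)-\phi_a(a-1)\big)&=2\sqrt r-r-\frac{a(1-a)}{2+a(1-a)},\\
 a(1+a)\big(\phi_a(a)-\phi_a(a+1)\big)&=2\sqrt r-1+r\,\frac{a(1+a)}{2-a(1+a)}.
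\end{align*}
The first expression is at least $\sqrt r-\frac19>0$. Since $a\geq\frac23$ and $r\geq\frac15$, the second is at least $\frac2{\sqrt5}-1+\frac15\cdot\frac54>0$. Hence $\phi_a(q+a)<\eta_1$ for $q=-1,0,1$. In particular $\eta_1>\phi_a(a+1)>0$. Now
\[
 \det(\lambda-B_1)=\det(\lambda-S)\big(1-\phi_a(\lambda)/\eta_1\big),
\]
and $\phi_a(\lambda)\to+\infty$ as $\lambda$ decreases to $q$. So $B_1$ has one eigenvalue in each of the three intervals $(q,q+a)$. In the same way $\eta_2>0$, and $B_2$ has one eigenvalue in each interval $(q,q+b)$. By (\ref{eq:round}),
\[
 \mu_j=\mu_{j-1}^0+\mu_j^0+\mu_{j+1}^0,\qquad\sum_j(3-\mu_j)=3(p_1+p_2+1).
\]

\smallskip
\emph{Step 3: the numbers $\kappa_j$.} By (\ref{eq:energy-annulus}),
\begin{multline*}
 E_j(x)-P_j(x)=\sum_q\frac{|e^{-(j+q)T}x_{1,q}-e^{(j+q)T}x_{2,q}|^2}{s_{j+q}}\\
 -\frac{|\langle x_1,u\rangle|^2}{\eta_1}-\frac{|\langle x_2,v\rangle|^2}{\eta_2}.
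\end{multline*}
The sum over $q$ vanishes on a subspace of dimension $3$, so $\kappa_j\geq3$. For $j=0$, consider the four dimensional space of those $x$ for which there is a $\zeta\in\CC$ with
\[
 e^{-qT}x_{1,q}-e^{qT}x_{2,q}=\zeta\sqrt{c_q}\,s_q\qquad(q=-1,0,1).
\]
On this space the sum over $q$ equals $|\zeta|^2R$, and $\langle x_1,u\rangle-\langle x_2,v\rangle=\zeta R$. By the Schwarz inequality,
\[
 |\zeta|^2R^2\leq(\eta_1+\eta_2)\Big(\frac{|\langle x_1,u\rangle|^2}{\eta_1}+\frac{|\langle x_2,v\rangle|^2}{\eta_2}\Big).
\]
As $\eta_1+\eta_2=R$, this says that $E_0(x)\leq P_0(x)$. Thus $\kappa_0\geq4$.

Proposition \ref{prop:count} now gives $3N\geq3(p_1+p_2+1)+1$. Since $N$ is an integer, the lemma follows.
\end{proof}

\subsection{Proof of the sharp bound}
Let $\tau=1/T_0=\tanh T_0$.

\begin{lemma}\label{lem:calculus}
We have $\tau>\frac56$. If $a,b\in[\frac23,1)$ and $a+b\geq2\tau$, then (\ref{eq:artanh}) holds, with equality only if $a=b=\tau$.
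\end{lemma}

\begin{proof}
The function $\chi(x)=\artanh x-1/x$ on $(0,1)$ vanishes at $\tau$, and $\chi'(x)=1/(x^2(1-x^2))>0$. Since $\log11=2.397\ldots$, we have $\chi(\frac56)=\frac12\log11-\frac65<0$, and so $\tau>\frac56$. If $\frac23\leq x<\tau$, then $1-\tau^2<x^2<\tau^2$, and hence $\chi'(x)<\chi'(\tau)$. If $x>\tau$, then $\chi'(x)>\chi'(\tau)$. Therefore $\chi(x)\geq\chi'(\tau)(x-\tau)$ on $[\frac23,1)$, with equality only at $\tau$. Add the inequalities for $x=a$ and $x=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
Suppose that $\ell_1+\ell_2\geq k-1+2\tau$. We will show that $k=1$, $T=T_0$ and $\rho_1=\rho_2\equiv\tau$. Since the critical catenoid has $\bar\sigma_1=4\pi\tau$, this proves both the inequality and the statement about equality.

By Lemma \ref{lem:long}, $p_1+p_2\leq N-1\leq k-1$. On the other hand $p_1+p_2\geq\ell_1+\ell_2-2>k-2$. Hence
\[
 p_1+p_2+1=N=k,\qquad a+b\geq2\tau>\tfrac53,
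\]
and in particular $a,b>\frac23$. Thus none of the three conditions which imply $N\geq p_1+p_2+2$ can hold. Let $r$ be as in (\ref{eq:r}).

We have $1+a+b<4(a+b-1)\leq4ab$, and so $(1+a)(1+b)<5ab$. If $r<\frac15$, it follows that $e^{4T}(1-a)(1-b)<ab$, contrary to Lemma \ref{lem:short}. Therefore $r\geq\frac15$. In particular $a,b<1$, and (\ref{eq:artanh}) holds by Lemma \ref{lem:calculus}. Lemma \ref{lem:middle} now forces $r\geq1$, so that
\[
 2T\geq\artanh a+\artanh b\geq\frac1a+\frac1b.
\]
By Lemma \ref{lem:long} both inequalities are equalities. Hence $a=b=\tau$ and $T=T_0$.

Consider the system in the proof of Lemma \ref{lem:long}, but with $a'=b'=\tau$. It has $\mu_j'=\mu_j^0$ and $\kappa_j\geq1$ for all $j$, and $\kappa_0=2$ because $2/\tau=2T$. Thus $\sum_j(\kappa_j-\mu_j')\geq k+1>N$. Let $F$ be given by Proposition \ref{prop:count}(ii). For $j\neq0$ the form (\ref{eq:scalar}) has eigenvalues $-\tau$ and $2j\coth(2jT)-\tau>0$, so $\widehat F(j)=0$. For $j=0$ its kernel is spanned by $(1,-1)$. Hence $F_1=-F_2$ is a non-zero constant, and (\ref{eq:ode}) gives $\rho_1=\rho_2\equiv\tau$. Then $p_1=p_2=0$ and $k=1$, as claimed.

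The sharpness of the bound is due to Fraser and Schoen. By \cite[Theorem 1.1]{FS3}, finitely many compact surfaces can be joined along their boundaries by small necks in such a way that the boundary length and each Steklov eigenvalue converge to those of the disjoint union. The disjoint union of the critical catenoid and $k-1$ unit disks has $\sigma_k=1$ and boundary length $4\pi/T_0+2\pi(k-1)$, and the joined surface is an annulus.
\end{proof}

\section{The M\"obius band}\label{sec:mobius}

In this section $M=M_T$, and we write $\rho,\ell,J,B$ for $\rho_1,\ell_1,J_1,B_1$. Recall that $\bar\sigma_k(g)=2\pi\ell$ and $\coth T_*=\sqrt3$. For $T\geq T_*$ a scalar system suffices.

\begin{proposition}\label{prop:mobius-long}
If $T\geq T_*$, then $\ell\leq k-1+\coth T$. Equality implies that $k=1$ and that $\rho$ is constant.
\end{proposition}

\begin{proof}
Let $\lambda=\coth T-1\in(0,1)$, and take $n=1$, $S=0$, $J=1$, $B=\lambda$. The sequence $j\coth jT-j=2j/(e^{2jT}-1)$ is strictly decreasing for $j\geq1$. By (\ref{eq:energy-mobius}), $\Lambda_j\leq j+\lambda$ for all $j\geq0$, with equality only for $j=1$. For $j<0$ we have $\Lambda_j>0>j+\lambda$. So $\kappa_j=1$ for $j\geq0$ and $\kappa_j=0$ for $j<0$. Proposition \ref{prop:count}(i) gives
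\[
 k\geq N\geq\sum_j(\kappa_j-\mu_j)=\lceil\ell-\lambda\rceil,
\]
which is the inequality. If $\ell=k+\lambda$, then $\sum_j(\kappa_j-\mu_j')=k+1>N$. The function $F$ of Proposition \ref{prop:count}(ii) must be a multiple of $e^{i\theta}$. Then (\ref{eq:ode}) gives $\rho\equiv1+\lambda$, and so $k=1$.
\end{proof}

For $T<T_*$ we use a system of rank two, modelled on that of Lemma \ref{lem:short}. Given $\delta\in(0,1)$, take $S=\diag(0,1)$ and
\begin{equation}\label{eq:mobius-system}
 J=\begin{pmatrix}-\delta&\sqrt{1-\delta^2}\\ \sqrt{1-\delta^2}&\delta\end{pmatrix},\qquad B=\frac12(J+\delta I).
\end{equation}
The matrix of $E_j$ is $\diag(\Lambda_j,\Lambda_{j+1})$, and so the determinant of $E_j-P_j$ is
\[
 D_j(\delta)=(\Lambda_j+\delta j)\big(\Lambda_{j+1}-\delta(j+1)\big)-(1-\delta^2)\big(j+\tfrac12\big)^2.
\]
Let $\delta_*=2\sqrt3-3$. Note that $(1+\delta_*)/2=\sqrt3-1$.

\begin{lemma}\label{lem:determinant}
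If $T<T_*$, then there is $\delta\in(0,\delta_*)$ such that $D_j(\delta)<0$ for all $j\in\ZZ$.
\end{lemma}

\begin{proof}
Since $D_{-1-j}=D_j$, we may assume $j\geq0$. The addition formulas for the hyperbolic functions give
\begin{equation}\label{eq:det}
 D_j(\delta)=\omega_j(\sinh T-\delta\cosh T)-\frac{1-\delta^2}4,
\end{equation}
where
\[
 \omega_j=\begin{cases}
 \dfrac{j(j+1)}{\sinh(jT)\cosh((j+1)T)}&j\text{ odd},\\[3mm]
 -\dfrac{j(j+1)}{\cosh(jT)\sinh((j+1)T)}&j\text{ even}.
 \end{cases}
\]
If $\tanh T<\delta_*$, we simply take $\delta=\tanh T$.

It remains to treat $\delta_*\leq\tanh T<1/\sqrt3$. We first show that $\omega_j\leq\omega_1$ for all $j\geq 0$. This is clear for even $j$. Since $\delta_*^2>\frac15$, we have $\cosh2T>\frac32$. Hence $\cosh4T=2\cosh^22T-1\geq2\cosh2T$. Using $\cosh((2l+2)T)\geq\frac32\cosh(2lT)$, we obtain by induction that $\cosh(2lT)\geq l\cosh2T$ for all $l\geq1$. Together with $\sinh jT\geq j\sinh T$, this gives $\omega_j\leq\omega_1$ for odd $j$.

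By (\ref{eq:det}) it follows that $D_j(\delta)\leq D_1(\delta)$ whenever $\delta\leq\delta_*$. By continuity it is now enough to prove $D_1(\delta_*)<0$. We have
\[
 D_1(\delta_*)=W(\tanh T)-(3\sqrt3-5),\qquad W(y)=2\Big(1-\frac{\delta_*}y\Big)\frac{1-y^2}{1+y^2},
\]
and $W(1/\sqrt3)=1-\sqrt3\,\delta_*=3\sqrt3-5$. On $(\delta_*,1/\sqrt3]$ the function
\[
 \frac{W'(y)}{W(y)}=\frac{\delta_*}{y(y-\delta_*)}-\frac{4y}{1-y^4}
\]
is decreasing, and at the right endpoint it equals
\[
 \frac{3\delta_*}{3\sqrt3-5}-\frac{3\sqrt3}2>7-3>0.
\]
So $W$ is strictly increasing on $[\delta_*,1/\sqrt3]$, and $D_1(\delta_*)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mobius}]
We must show that $\ell\leq k-1+\sqrt3$, and we may assume $\ell>1$. If $T\geq T_*$, this follows from Proposition \ref{prop:mobius-long}. Moreover equality then holds exactly when $T=T_*$, $k=1$ and $\rho$ is constant, which is the case of the critical M\"obius band.

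If $T<T_*$, use the system (\ref{eq:mobius-system}) with $\delta$ as in Lemma \ref{lem:determinant}. Each form $E_j-P_j$ has negative determinant, so $\kappa_j=1$ for all $j$. The eigenvalues of $jJ+B$ are $\frac\delta2\pm(j+\frac12)$. Hence $\mu_j=0$ if $|j+\frac12|<\ell-\frac\delta2$, and $\mu_j=1$ otherwise. Proposition \ref{prop:count} gives
\[
 2k\geq2N\geq2\Big\lceil\ell-\frac{1+\delta}2\Big\rceil.
\]
Therefore $\ell\leq k+\frac{1+\delta}2<k-1+\sqrt3$.

Sharpness again follows from \cite[Theorem 1.1]{FS3}, applied to the critical M\"obius band and $k-1$ unit disks.
\end{proof}

The two theorems give sharp area bounds for free boundary minimal surfaces in terms of the number of small eigenvalues.

\begin{corollary}
Let $\Sigma$ be an immersed free boundary minimal surface in a Euclidean unit ball, with exactly $N$ Steklov eigenvalues less than $1$. If $\Sigma$ is an annulus, its area is at most $\pi(2/T_0+N-1)$. If $\Sigma$ is a M\"obius band, its area is at most $\pi(\sqrt3+N-1)$. Both inequalities are strict when $N\geq2$.
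\end{corollary}

\begin{proof}
The coordinate functions are Steklov eigenfunctions with eigenvalue $1$, so $\sigma_N=1$. By the divergence theorem the boundary length is twice the area. Apply Theorems \ref{thm:annulus} and \ref{thm:mobius} with $k=N$.
\end{proof}

\section{Non-orientable surfaces}\label{sec:nonorientable}

In this section we prove Theorem \ref{thm:nonorientable}. The test functions are of the kind used in Lemma \ref{lem:short}. As there is no longer a circle action, we count them with the Riemann--Roch theorem, in the spirit of the index estimates for minimal surfaces in \cite{MM} and \cite{F}.

We need a classical fact about real algebraic curves without real points; see \cite[Section 2]{GH}. Let $X$ be a closed Riemann surface of genus $\gamma$ with a fixed point free antiholomorphic involution $\iota$. Then in every degree congruent to $\gamma+1$ modulo $2$ there is a holomorphic line bundle on $X$ to which $\iota$ lifts as an antiholomorphic, fiberwise antilinear map with square $-1$. The following consequence is also well known.

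\begin{lemma}\label{lem:bundle}
There is a holomorphic line subbundle $\mathcal L\subset X\times\CC^2$ of degree at least $-(\gamma+1)$ such that $\mathcal L_x\perp\mathcal L_{\iota(x)}$ for all $x\in X$.
\end{lemma}

\begin{proof}
Take a line bundle as above of degree $\gamma+1$. By Riemann--Roch it has a non-zero holomorphic section $\zeta$. The lift of $\iota$ acts on sections by an antilinear map $\zeta\mapsto\zeta^*$ with $\zeta^{**}=-\zeta$. The meromorphic function $w=\zeta^*/\zeta$ has degree at most $\gamma+1$. Applying $*$ to the equation $\zeta^*=w\zeta$ gives $w\circ\iota=-1/\bar w$. The pullback of the tautological bundle by $[1:w]:X\to\CC\mathbb P^1$ therefore has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonorientable}]
As before, $\sigma_k(g)=1$ and $N\leq k$. Each boundary component of $M$ has a collar conformal to an annulus $\{1\leq|z|<1+\epsilon\}$, and we attach the unit disk to it. The orientable double cover of the resulting closed surface is a Riemann surface $X$ of genus $\gamma$, with an involution $\iota$ as above. The double cover $\widetilde M$ of $M$ is the complement in $X$ of $2m$ open coordinate disks. We give $\widetilde M$ the lifted metric, and denote its form $Q$ by $\widetilde Q$.

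Let $\mathcal L$ be as in Lemma \ref{lem:bundle}, and let $F:\widetilde M\to\CC^2$ be a holomorphic section of $\mathcal L$ which is smooth up to the boundary. Then $f=F+F\circ\iota$ descends to a harmonic function on $M$. Its two summands are pointwise orthogonal. So are their differentials, because $F\circ\iota$ is antiholomorphic. Hence the linear map $F\mapsto f$ is injective, and
\begin{equation}\label{eq:descend}
 Q(f)=\widetilde Q(F).
\end{equation}

Fix a boundary circle $\Gamma=\{z=e^{i\theta}\}$ of $\widetilde M$, where $z$ is a holomorphic coordinate and $\widetilde M$ lies on the side $|z|\geq1$. Let $\rho\,d\theta$ be its arclength element, let $2\pi\ell_\Gamma$ be its length, and put $p_\Gamma=\lceil\ell_\Gamma\rceil-1$. By Green's formula and the Cauchy--Riemann equations, $\widetilde Q(F)=\sum_\Gamma I_\Gamma$, where
\[
 I_\Gamma=\int_0^{2\pi}\big(\re\langle i\p_\theta F,F\rangle-\rho|F|^2\big)\,d\theta.
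\]
Choose a nowhere vanishing holomorphic section $s$ of $\mathcal L$ near $\{|z|\leq1\}$. On $\Gamma$ let $\beta=\re\langle i\p_\theta s,s\rangle/|s|^2$. This is minus the radial derivative of the subharmonic function $\log|s|$, so its mean $\beta_0$ is non-positive. Choose a real function $\psi$ on $\Gamma$ with $\psi'=(\rho-\ell_\Gamma)-(\beta-\beta_0)$, and define a scalar function $G$ on $\Gamma$ by
\[
 F=G\,e^{-ip_\Gamma\theta}e^{-i\psi}\,\frac{s}{|s|}.
\]
Substituting, we find
\begin{equation}\label{eq:circle}
 I_\Gamma=2\pi\sum_j(p_\Gamma-\ell_\Gamma+\beta_0-j)|\widehat G(j)|^2.
\end{equation}
Since $p_\Gamma<\ell_\Gamma$, this is negative if $G$ is non-zero and extends holomorphically to the unit disk.

We now produce sections for which every $G$ extends in this way. Splitting the Fourier series, write $-i\psi-\log|s|=\xi_++\xi_-$ on $\Gamma$, where $\xi_+$ is holomorphic in $|z|<1$, $\xi_-$ is holomorphic in $|z|>1$, and both are smooth up to $\Gamma$. Form a holomorphic line bundle $\mathcal L'$ on $X$ by gluing $\mathcal L$, over the interior of $\widetilde M$, to the trivial bundle over each disk $\{|z|<1+\epsilon\}$, with $\epsilon$ small. On the overlap we identify the section $z^{-p_\Gamma}e^{\xi_-}s$ with $1$. Deforming $\xi_-$ to zero does not change the degree, and so
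\[
 \deg\mathcal L'=\deg\mathcal L+\sum_\Gamma p_\Gamma\geq-(\gamma+1)+\frac{L_g(\p M)}\pi-2m.
\]
A holomorphic section of $\mathcal L'$ restricts to a section $F$ of $\mathcal L$ which near each $\Gamma$ has the form $G_0z^{-p_\Gamma}e^{\xi_-}s$, with $G_0$ holomorphic in $|z|<1+\epsilon$. Thus $F$ is smooth up to the boundary, and $G=e^{-\xi_+}G_0$ extends holomorphically to the unit disk. By (\ref{eq:descend}) and (\ref{eq:circle}), $Q(f)<0$ unless the section is zero. Lemma \ref{lem:minmax} and Riemann--Roch now give
\[
 2k\geq\dim H^0(X,\mathcal L')\geq\deg\mathcal L'+1-\gamma\geq\frac{L_g(\p M)}\pi-2\gamma-2m.
\]
Since $\bar\sigma_k(g)=L_g(\p M)$, the theorem follows.
\end{proof}

\begin{remark}
Attaching a disk shows that $\sigma_k^*(M)-2\pi k$ is non-decreasing in $k$ (\cite{P}, \cite{FS3}). By \cite{K1} and Theorem \ref{thm:nonorientable}, this sequence is bounded for every compact surface with boundary. It is constant for the disk, and by Theorems \ref{thm:annulus} and \ref{thm:mobius} it is constant for the annulus and the M\"obius band. We do not know whether it is eventually constant for every surface.
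\end{remark}

\end{document}
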